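\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\nf}{nf}
\DeclareMathOperator{\rk}{rk}
\newcommand{\LieF}{\mathrm{Lie}_F}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\swapnumbers
\theoremstyle{definition}
\newtheorem{noth}{}[section]
\newtheorem{rem}[noth]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[noth]{Proposition}
\newtheorem{lemma}[noth]{Lemma}
\newtheorem{cor}[noth]{Corollary}
\newtheorem{thm}[noth]{Theorem}

\begin{document}

\begin{center}
{\bf\Large Bounds for Brauer Characters of Symmetric Groups\\[2pt]
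and the Projective Part of Lie Modules}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Let $D$ be a simple $\Sym_n$-module in characteristic $p$, with Brauer character $\varphi$ and depth $\ell$, and let $g$ be a $p$-regular element moving $s$ points. We prove that $\varphi(g)/\varphi(1)\to0$ as $\ell s/n\to\infty$, uniformly in $p$. If every non-trivial cycle length of $g$ occurs at least four times, the decay is exponential in $\ell s/n$, as in Roichman's theorem on ordinary characters. We obtain similar bounds for the non-maximal Jordan blocks of elements of order $p$, and for first cohomology. As an application, the projective cover of $D$ occurs $(1+o(1))\dim(D)/n$ times as a direct summand of the Lie module $\LieF(n)$, whenever $\dim(D)\geq\exp(C_p(\log n)^3)$. This includes the principal block, and the case where $n$ is a power of $p$.

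\smallskip\noindent
{\bf Keywords:} symmetric group, Brauer character, character ratio, Jordan block, Lie module

\noindent
{\bf MR Subject Classification:} 20C20, 20C30, 17B01
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $F$ be an algebraically closed field of characteristic $p>0$. The Lie module $\LieF(n)$ of the symmetric group $\Sym_n$ is the multilinear part of the free Lie algebra on $n$ generators. Bryant, Danz, Erdmann and M\"uller \cite{BDEM} investigate its non-projective summands. They point out that one other part of its decomposition is unknown, namely the projective summands in the principal block. We determine the multiplicities of these summands asymptotically. To do so we prove bounds that hold for arbitrary simple $F\Sym_n$-modules, and these bounds are the main results of the paper.

\begin{noth}\label{noth:problem}
Write $n=mp^d$ with $p\nmid m$. For a $p$-regular partition $\lambda$ of $n$, let $D^\lambda$ be the corresponding simple module and $\varphi^\lambda$ its Brauer character. Let $a_\lambda$ be the multiplicity of the projective cover $P^\lambda$ as a direct summand of $\LieF(n)$. These numbers describe the module $\mathrm{Lie}^{\max}(n)$, which governs the loop space decompositions of Selick--Wu \cite{SW}. Put
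\begin{equation}\label{equ:b}
b_\lambda:=\frac1n\sum_{j\mid m}\mu(j)\,\varphi^\lambda(\sigma_j),
\end{equation}
where $\sigma_j$ has $n/j$ cycles of length $j$. Bryant--Erdmann \cite{BE} show that $a_\lambda=b_\lambda$ outside the principal block. Inside it this fails: for $n=8$, $p=2$ and $\lambda=(6,2)$ one has $a_\lambda=2$ and $b_\lambda=14/8$; see \cite{BDEM}. Bryant--Lim--Tan \cite{BLT} show that the projective part has asymptotically full dimension if $n$ is not a $p$-power, but this does not estimate any individual $a_\lambda$.

One expects $a_\lambda$ to be close to $\dim(D^\lambda)/n$. This requires the values $\varphi^\lambda(\sigma_j)$ to be comparatively small, and $D^\lambda$ to be nearly free over certain $p$-subgroups. The difficulty is that no workable formula is known for $\varphi^\lambda$, or even for $\varphi^\lambda(1)$.
\end{noth}

\begin{noth}
For ordinary characters there is a well-developed theory of such bounds. Roichman \cite{Ro} proved that
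$$|\chi^\lambda(g)|\leq e^{-c\ell s/n}\chi^\lambda(1),\qquad\text{where }\ell=n-\max(\lambda_1,\lambda_1'),$$
$s$ is the number of points moved by $g$, and $c>0$ is an absolute constant. Stronger bounds for many elements are due to Fomin--Lulov \cite{FL} and Larsen--Shalev \cite{LS}. These results rest on the Murnaghan--Nakayama rule and the hook formula.

For modular representations, Guralnick--Saxl \cite{GS} and Guralnick--Malle \cite{GM} bound eigenspaces by counting the conjugates needed to generate the group. This method saves at best a constant factor. Bounds for Brauer characters of groups of Lie type are proved in \cite{BLST}. For $\Sym_n$ we know of no earlier general result showing that Brauer character ratios tend to $0$.
\end{noth}

\begin{noth}
Define the \emph{depth} of $D^\lambda$ to be $\ell:=n-\max(\lambda_1,\lambda_1^*)$, where $D^{\lambda^*}\cong D^\lambda\otimes\sgn$. One has $\ell\geq\log\dim(D^\lambda)/\log n$. We prove the following, with constants $c,C>0$ independent of $n$, $p$ and $\lambda$.

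\smallskip
(a)\, Every $p$-regular element $g\neq1$ moving $s$ points satisfies
$$|\varphi^\lambda(g)|\leq C\,(\ell s/n)^{-1/7}\,\varphi^\lambda(1)\qquad\text{if }\ell\geq1.$$
If each non-trivial cycle length of $g$ occurs at least four times, then
$$|\varphi^\lambda(g)|\leq 3e^{-c\ell s/n}\,\varphi^\lambda(1).$$
See Theorems~\ref{thm:all} and \ref{thm:exp}(a).

\smallskip
(b)\, If $H\leq\Sym_n$ acts semiregularly on the $s$ points it moves, with at least four orbits there, then $D^\lambda$ is a free $FH$-module up to a summand of dimension at most $3|H|e^{-c\ell s/n}\dim(D^\lambda)$. See Theorem~\ref{thm:exp}(b). For $|H|=p$ this bounds the Jordan blocks of size less than $p$.

\smallskip
(c)\, If $\ell\geq1$, then $\dim H^1(\Sym_n,D^\lambda)\leq 6e^{-c\ell}\dim(D^\lambda)$. See Corollary~\ref{cor:H1}; the general bound of Guralnick--Hoffman \cite{GH} is $\frac12\dim(D^\lambda)$.

\smallskip
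For the Lie module we deduce in Theorem~\ref{thm:lie} that the formula of Bryant--Erdmann holds in the principal block up to a relative error that is exponentially small in $\ell$, once $\ell\geq C_p(\log n)^2$. In this range $a_\lambda\sim\dim(D^\lambda)/n$. We do not determine $a_\lambda$ exactly. Nor do we obtain an exponential bound for all elements, or the power bounds of \cite{FL,LS}.
\end{noth}

\begin{noth}
Section~\ref{sec:pre} fixes notation. Section~\ref{sec:fix} contains the central estimate, Theorem~\ref{thm:fix}, on fixed spaces of certain abelian $p'$-subgroups. Its proof uses only linear algebra and one vanishing property of the module. The eigenspaces of such subgroups have been used to measure representations before, for instance in the lower bounds on dimensions in \cite{KMT}. One step of our proof adapts the majority vote algorithm of Boyer--Moore \cite{BM}. Section~\ref{sec:char} derives the character bounds, treating long cycles by a linear version of Rokhlin's tower argument. Section~\ref{sec:lie} deals with the Lie module.
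\end{noth}

\section{Prerequisites}\label{sec:pre}

\begin{noth}\label{noth:general}
{\bf Generalities.}\,
(a)\, Modules are finite-dimensional and non-zero unless they arise as subquotients. We write $M^H$ for the fixed space of a subgroup $H$, and $\varphi_M$ for the Brauer character of $M$. Let $\Omega:=\{1,\ldots,n\}$. For $Y\subseteq\Omega$, the symmetric and alternating groups on $Y$ are $\Sym(Y)$ and $\Alt(Y)$. We often use that
\begin{equation}\label{equ:gen}
\langle\Alt(Y),\Alt(Y')\rangle=\Alt(Y\cup Y')\quad\text{if }|Y|,|Y'|\geq3\text{ and }Y\cap Y'\neq\emptyset .
\end{equation}

(b)\, Let $\nf_H(M)$ be the least dimension of a complement to a free direct summand of the $FH$-module $M$. Then $\nf_H(M\otimes N)\leq\nf_H(M)\nf_H(N)$. Since free modules are projective and injective, $\nf_H(M)\leq\nf_H(N)+\nf_H(M/N)$ for each submodule $N$.
\end{noth}

\begin{noth}\label{noth:depth}
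{\bf Depth.}\,
The depth of a simple module $D$ is the least $j$ such that $D$ or $D\otimes\sgn$ is a composition factor of the permutation module on ordered $j$-tuples of distinct points. By \cite{J} this agrees with the definition above. In particular $\dim(D)\leq n^\ell$ if $D$ has depth $\ell$.

The \emph{depth} of an arbitrary $F\Sym_n$-module $M$ is the least depth $\ell$ of a simple submodule. Then
\begin{equation}\label{equ:vanish}
M^{\Alt(Y)}=0\quad\text{whenever }|\Omega\smallsetminus Y|<\ell .
\end{equation}
Indeed, a fixed vector generates a quotient of $\ind_{\Alt(Y)}^{\Sym_n}(F)$, and all composition factors of this module have depth at most $|\Omega\smallsetminus Y|$. Property (\ref{equ:vanish}) is all that we shall use about $M$.
\end{noth}

\begin{noth}\label{noth:sites}
{\bf Sites and weights.}\,
Let $q:=3$ if $p\neq3$, and $q:=4$ if $p=3$. A \emph{site} is a subset $\Sigma\subseteq\Omega$ of size $q$. Let $K_\Sigma$ be the normal subgroup of order $q$ of $\Sym(\Sigma)$. It is an abelian $p'$-subgroup of $\Alt(\Sigma)$, and $\Sym(\Sigma)$ permutes its $q-1$ non-trivial characters transitively.

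Given $r$ disjoint sites, let $K$ be the direct product of their groups. Up to conjugacy $K$ depends only on $r$. An $F\Sym_n$-module is the direct sum of its weight spaces $M_\chi$, where $\chi$ runs through the linear characters of $K$. We regard $\chi$ as a random variable, taking each value with probability $\dim(M_\chi)/\dim(M)$. Let $u(\chi)$ be the number of sites on which $\chi$ is non-trivial.
\end{noth}

\begin{lemma}\label{lemma:half}
Let $B$ be a disjoint union of at least two sites, and let $K$ be the product of their groups. If $N$ is an $F\Sym(B)$-module with $N^{\Alt(B)}=0$, then $\dim(N^K)\leq\frac12\dim(N)$.
\end{lemma}

\begin{proof}
Arrange $B$ on a circle so that the sites are arcs, and let $K'$ be the conjugate of $K$ under rotation by one step. The groups of a site and of its rotate generate the alternating group on $q+1$ points. This is because $\Alt_4$ is generated by any two of its Sylow $3$-subgroups, and $\Alt_5$ by any two of its Sylow $2$-subgroups. By (\ref{equ:gen}) we get $\langle K,K'\rangle=\Alt(B)$, so $N^K\cap N^{K'}=0$.
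\end{proof}

\section{Fixed Spaces}\label{sec:fix}

In this section $M$ is an $F\Sym_n$-module of depth $\ell$. We cut $\Omega$ into a number of large cells proportional to $\ell$. We first show that few vectors are fixed by the alternating groups of nearly all cells. Each cell whose alternating group has no fixed vectors then contributes a factor $1/2$, by Lemma~\ref{lemma:half}.

\begin{lemma}\label{lemma:gain}
Let $B_1,\ldots,B_j\subseteq\Omega$ be disjoint sets of size $k$, where $3\mid k$, and let $a_1,\ldots,a_j$ be distinct points outside them. Let $t_i$ be a $3$-cycle moving $a_i$ and two points of $B_i$. If $W\subseteq M$ is a subspace fixed pointwise by every $\Alt(B_i)$, then
$$\dim\big((1-t_1)\cdots(1-t_j)W\big)\leq(3/k)^j\dim(M).$$
\end{lemma}

\begin{proof}
For each $i$, choose $x_{i,1},\ldots,x_{i,k/3}\in\Sym(B_i\cup\{a_i\})$ such that the $3$-cycles $t_{i,v}:=x_{i,v}t_ix_{i,v}^{-1}$ have disjoint supports. The only point of $B_i\cup\{a_i\}$ outside $x_{i,v}B_i$ is moved by $t_{i,v}$. Hence $t_{i,w}\in\Alt(x_{i,v}B_i)$ for $w\neq v$.

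For $\mathbf v\in\{1,\ldots,k/3\}^j$ put $x_{\mathbf v}:=\prod_ix_{i,v_i}$ and $\partial_{\mathbf v}:=\prod_i(1-t_{i,v_i})$, and let $\partial:=\prod_i(1-t_i)$. Then $\partial_{\mathbf w}x_{\mathbf v}W=0$ for $\mathbf w\neq\mathbf v$, while $\partial_{\mathbf v}x_{\mathbf v}W=x_{\mathbf v}\partial W$. So the image of the linear map $(\partial_{\mathbf v})_{\mathbf v}\colon M\to\bigoplus_{\mathbf v}M$ contains $\bigoplus_{\mathbf v}x_{\mathbf v}\partial W$.
\end{proof}

\begin{noth}\label{noth:cells}
{\bf Cells.}\,
Suppose that $J:=\lfloor2^{-28}\ell\rfloor\geq1$. Let $k$ be the largest multiple of $12$ with $70Jk\leq n$. Fix disjoint sets $B_1,\ldots,B_{70J}\subseteq\Omega$ of size $k$, called \emph{cells}. Since $n\geq\ell\geq2^{28}J$, we have
\begin{equation}\label{equ:param}
k\geq3\cdot2^{20},\qquad n\leq71Jk,\qquad201J\leq\ell,\qquad\sum_{j\leq J}\binom{70J}{j}\leq(70e)^J\leq2^{8J}.
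\end{equation}
\end{noth}

\begin{prop}\label{prop:young}
In the situation of \ref{noth:cells}, let $W\subseteq M$ be the common fixed space of the alternating groups of some $69J$ or more cells. Then $\dim(W)\leq2^{-12J}\dim(M)$.
\end{prop}

\begin{proof}
To \emph{test} a subspace $V$ by a $3$-cycle $t$ means to replace it by two subspaces: $V\cap\ker(1-t)$, where the test is said to be \emph{passed}, and $(1-t)V$, where it is \emph{failed}. Their dimensions add up to $\dim(V)$. Starting from $W$, we build a binary tree of tests. Then $\dim(W)$ is the sum of the dimensions at the leaves. Along each path, the $3$-cycles of the failed tests will have disjoint supports, and the current subspace $V$ lies in $\prod(1-t)W$, the product being over these $3$-cycles. We also maintain a set $Y$ such that $\Alt(Y)$ fixes $V$ pointwise.

\smallskip
\emph{First phase.} Examine the given cells one at a time. The set $Y$ is a union of cells, initially empty, and $V$ is also fixed by the alternating group of each cell not yet examined. Let $B'$ be the next cell. If $Y$ is empty, put $Y:=B'$. Otherwise choose a cell $B\subseteq Y$, and test by a $3$-cycle moving two points of $B$ and one point of $B'$.
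\begin{itemize}
\item If the test is passed, replace $Y$ by $Y\cup B'$. This is allowed by (\ref{equ:gen}).
\item If it is failed, replace $Y$ by $Y\smallsetminus B$, and discard both $B$ and $B'$. This is allowed because the $3$-cycle centralizes the alternating groups of $Y\smallsetminus B$ and of the remaining cells.
\end{itemize}
The phase ends after $J$ failures, or when all cells have been examined. An outcome is determined by the cells $B'$ at which failures occurred, so there are at most $2^{8J}$ outcomes. It suffices to show that each has $\dim(V)\leq2^{-20J}\dim(M)$. If there were $J$ failures, this follows from Lemma~\ref{lemma:gain}, since $3/k\leq2^{-20}$.

\smallskip
\emph{Second phase.} Suppose that there were fewer than $J$ failures. Then $Y$ consists of at least $67J$ cells, which we declare \emph{available}. Let $Z$ be the set of points outside $Y$ that are not moved by a failed $3$-cycle. By (\ref{equ:param}) we have $|Z|\leq4Jk$. Examine the points $a\in Z$ one at a time. Choose an available cell $B$, and test by a $3$-cycle moving $a$ and two points of $B$.
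\begin{itemize}
\item If the test is passed, add $a$ to $Y$.
\item If it is failed, remove these two points from $Y$, and declare $B$ unavailable.
\end{itemize}
The phase ends after $66J$ further failures, or when $Z$ is exhausted. Thus an available cell always exists.

If $Z$ is exhausted with fewer failures, then every point outside $Y$ is moved by a failed $3$-cycle. Hence $|\Omega\smallsetminus Y|<201J\leq\ell$, and the subspace at this leaf is zero by (\ref{equ:vanish}).

There are at most $\binom{|Z|}{66J}$ other leaves. At each of them the factors $1-t$ commute, so we may apply Lemma~\ref{lemma:gain} to the failures of the second phase alone. The dimensions at these leaves therefore add up to at most
$$\binom{4Jk}{66J}\Big(\frac3k\Big)^{66J}\dim(M)\leq\Big(\frac{12e}{66}\Big)^{66J}\dim(M)\leq2^{-66J}\dim(M).\qedhere$$
\end{proof}

\begin{thm}\label{thm:fix}
Let $M$ be an $F\Sym_n$-module of depth $\ell$, and let $K$ be the product of the groups of $r$ disjoint sites. Then
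$$\dim(M^K)\leq3\exp(-2^{-28}\ell r/n)\dim(M).$$
\end{thm}

\begin{proof}
Since $r\leq n/3$, the claim is trivial for $\ell<2^{28}$. So we use the notation of \ref{noth:cells}. Put $\Gamma:=\prod_i\Sym(B_i)$ and $G_i:=\Alt(B_i)$.

For $S\subseteq\{1,\ldots,70J\}$ define an $F\Gamma$-module $M_S$ as follows. Start with $N=M$. For $i=1,2,\ldots$ in turn, replace $N$ by $N/N^{G_i}$ if $i\in S$, and by $N^{G_i}$ if $i\notin S$. Then $M$ has a $\Gamma$-stable filtration with factors $M_S$.

If $x$ and $y$ generate $G_i$, then $v\mapsto((x-1)v,(y-1)v)$ embeds $N/N^{G_i}$ in $N\oplus N$. This embedding commutes with $\Sym(B_j)$ for $j\neq i$. Moreover $N/N^{G_i}$ has no non-zero $G_i$-fixed vectors, because $G_i$ is perfect. It follows that:
\begin{itemize}
\item[(i)] $(M_S)^{G_i}=0$ for all $i\in S$;
\item[(ii)] $M_S$ embeds in $2^{|S|}$ copies of the common fixed space in $M$ of the $G_i$ with $i\notin S$.
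\end{itemize}
By (ii), Proposition~\ref{prop:young} and (\ref{equ:param}),
\begin{equation}\label{equ:few}
\sum_{|S|\leq J}\dim(M_S)\leq2^{8J}\,2^{J}\,2^{-12J}\dim(M)=2^{-3J}\dim(M).
\end{equation}

Divide each cell into sites. For a set $T$ of indices, let $K_T$ be the product of the groups of all sites in the cells $B_i$ with $i\in T$. The fixed space of $K_{\{i\}}$ is a submodule for the other factors of $\Gamma$, and it inherits (i) for them. So repeated use of Lemma~\ref{lemma:half} gives
$$\dim(M^{K_T})=\sum_S\dim\big((M_S)^{K_T}\big)\leq\sum_S2^{-|S\cap T|}\dim(M_S).$$

Let $\tau:=\min(70J,\lfloor qr/k\rfloor)$. If $|T|=\tau$, then $K_T$ is conjugate to a subgroup of $K$, so that $\dim(M^K)\leq\dim(M^{K_T})$. We average over all such $T$. For $|S|>J$, Maclaurin's inequality for elementary symmetric means shows that the average of $2^{-|S\cap T|}$ is at most
$$\Big(1-\frac{|S|}{140J}\Big)^\tau\leq e^{-\tau/140}.$$
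Together with (\ref{equ:few}) this gives $\dim(M^K)/\dim(M)\leq e^{-\tau/140}+2^{-3J}\leq2e^{-\tau/140}$. Finally $\tau\geq140Jr/n-1$ and $J\geq2^{-28}\ell-1$, and $2e^{1/140+1/3}<3$.
\end{proof}

\begin{cor}\label{cor:prob}
Consider $r$ disjoint sites, and the random weight $\chi$ of \ref{noth:sites}.

\smallskip
{\rm(a)}\, For $0\leq\theta\leq1$ we have $\Ex\big(\theta^{u(\chi)}\big)\leq3\exp(-2^{-29}(1-\theta)\ell r/n)$.

\smallskip
{\rm(b)}\, Suppose that the sites are divided into classes of size at least $2$, and that the groups $K_\Sigma$ in each class are identified with one another. Then the probability that $\chi$ is constant on every class is at most $3\exp(-2^{-31}\ell r/n)$.
\end{cor}

\begin{proof}
(a) Form a set $T$ of sites by including each site independently with probability $1-\theta$. Then $\Ex(\theta^{u(\chi)})$ is the probability that $\chi$ is trivial on $T$. Put $x:=2^{-28}\ell/n\leq1$. By Theorem~\ref{thm:fix}, this probability is at most
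$$3\,\Ex\big(e^{-x|T|}\big)=3\big(1-(1-\theta)(1-e^{-x})\big)^r\leq3e^{-(1-\theta)xr/2}.$$

(b) Condition on the set of sites where $\chi$ is non-trivial. The group $\prod\Sym(\Sigma)$ permutes the weights with this support transitively. Hence the non-trivial components of $\chi$ are independent, and each is uniform on $q-1\geq2$ values. A class of size $j\geq2$ that meets the support is thus constant with probability at most $2^{1-j}\leq2^{-j/2}$. So the probability in question is at most $\Ex(2^{-u(\chi)/2})$, and (a) applies.
\end{proof}

From now on we put $c:=2^{-34}$.

\begin{cor}\label{cor:H1}
If $n\geq4$ and $D$ is simple of depth $\ell\geq1$, then $\dim H^1(\Sym_n,D)\leq6e^{-c\ell}\dim(D)$.
\end{cor}

\begin{proof}
Let $h:=\dim H^1(\Sym_n,D)$ and $\varepsilon:=3e^{-c\ell}$. There is a module $M$ with socle $D$ and $M/D\cong F^h$, and it has depth $\ell$. Take $r=\lfloor n/q\rfloor\geq n/8$ sites. As $K$ is a $p'$-group, Theorem~\ref{thm:fix} gives $h\leq\dim(M^K)\leq\varepsilon(h+\dim(D))$. This proves the claim if $\varepsilon\leq1/2$. Otherwise use $h\leq\dim(D)$, which holds because $\Sym_n$ has two generators.
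\end{proof}

\section{Brauer Characters and Jordan Blocks}\label{sec:char}

Again $M$ is any $F\Sym_n$-module of depth $\ell$, for example a simple module.

\begin{thm}\label{thm:exp}
{\rm(a)}\, Let $g\in\Sym_n$ be $p$-regular. Let $s'$ be the number of points lying in non-trivial cycles of $g$ whose length occurs at least four times. Then
$$|\varphi_M(g)|\leq3e^{-c\ell s'/n}\dim(M).$$

{\rm(b)}\, Let $H\leq\Sym_n$ act semiregularly on the $s$ points it moves, with at least four orbits on them. Then
$$\nf_H(M)\leq3|H|\,e^{-c\ell s/n}\dim(M).$$
\end{thm}

\begin{proof}
(a) Collect the non-trivial cycles of each length into as many groups of $q$ as possible. For each group, let $\Sigma$ consist of one point from each of its cycles, and take the sites $g^i\Sigma$. This gives $r\geq s'/8$ disjoint sites, which $g$ permutes without fixing any. So $g$ normalizes $K$ and permutes the weight spaces. Those that it moves contribute $0$ to $\varphi_M(g)$. A weight fixed by $g$ is constant on the $\langle g\rangle$-orbits of sites, under identifications given by powers of $g$. Now apply Corollary~\ref{cor:prob}(b).

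(b) In the same way, groups of $q$ orbits yield $r\geq s/8$ sites permuted freely by $H$. The weight spaces with trivial stabilizer in $H$ add up to a free direct summand. By Corollary~\ref{cor:prob}(b), a given $h\neq1$ fixes $\chi$ with probability at most $3e^{-c\ell s/n}$.
\end{proof}

An element with few long cycles need not normalize any group $K$. We use instead that it shifts sites along its cycles.

\begin{prop}\label{prop:eigen}
Let $h\geq2$, and let $g\in\Sym_n$ have $s_1$ points in cycles of length at least $4h$. Then every eigenspace $W$ of $g$ on $M$ satisfies
$$\frac{\dim(W)}{\dim(M)}\leq\frac{1+\log h}{h}+2h^2e^{-c\ell s_1/(nh)}.$$
\end{prop}

\begin{proof}
These cycles contain $R\geq s_1/(8h)$ disjoint segments of $qh$ consecutive points. Cut each segment into $h$ consecutive sites. For $1\leq i\leq h$, let $K_i$ be the product of the groups of the $i$-th sites of all segments. Conjugation by $g^{q(i-1)}$ identifies $K_1$ with $K_i$. So a weight of $K=\prod_i K_i$ is a sequence $(\chi_1,\ldots,\chi_h)$ of characters of $K_1$.

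Let $\mathcal T$ be a set of characters of $K_1$, and let $f_i\in FK_i$ be the idempotent projecting onto the weights with $\chi_i\in\mathcal T$. Then $f_i$ is the conjugate of $f_1$ under $g^{q(i-1)}$. Hence an eigenvector of $g$ killed by $f_1$ is killed by every $f_i$. Therefore
$$\frac{\dim(W)}{\dim(M)}\leq\Pr(\chi_1\in\mathcal T)+\Pr(\chi_i\notin\mathcal T\text{ for all }i).$$
Now include each character in $\mathcal T$ independently with probability $\beta:=(\log h)/h$. The expected value of the right-hand side is at most
$$\beta+(1-\beta)^h+\sum_{i<j}\Pr(\chi_i=\chi_j).$$
Here $(1-\beta)^h\leq1/h$. Corollary~\ref{cor:prob}(b), applied to the $2R$ sites of $K_iK_j$, bounds each term of the sum by $3e^{-c\ell s_1/(nh)}$.
\end{proof}

\begin{thm}\label{thm:all}
There is an absolute constant $C$ with the following property. If $M$ has depth $\ell\geq1$, and $g\neq1$ is a $p$-regular element moving $s$ points, then
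$$|\varphi_M(g)|\leq C\,(\ell s/n)^{-1/7}\dim(M).$$
\end{thm}

\begin{proof}
Put $t:=\ell s/n\leq s$. We may assume that $t$ is large. Let $L:=\sqrt t/4$.

Suppose first that at least $s/2$ of the moved points lie in cycles of length at most $L$. At most $3L^2\leq3s/16$ of them lie in cycles whose length occurs fewer than four times. So $s'\geq s/4$, and Theorem~\ref{thm:exp}(a) gives the bound $3e^{-ct/4}\dim(M)$.

Otherwise Proposition~\ref{prop:eigen} applies with $h=\lfloor L/4\rfloor$ and $s_1\geq s/2$. Every eigenvalue of $g$ then has multiplicity at most $\varepsilon\dim(M)$, where $\varepsilon=O(t^{-1/2}\log t)$. Since $g$ is conjugate to all generators of $\langle g\rangle$, the multiplicity $m_j$ of an eigenvalue depends only on its order $j$. Writing $\Phi$ for Euler's function, we get
$$\varphi_M(g)=\sum_j\mu(j)m_j,\qquad\dim(M)=\sum_j\Phi(j)m_j.$$
As $\Phi(j)\geq\sqrt{j/2}$, at most $2x^2$ integers $j$ have $\Phi(j)\leq x$. Hence $|\varphi_M(g)|/\dim(M)\leq2x^2\varepsilon+1/x$. Taking $x=\varepsilon^{-1/3}$ gives $3\varepsilon^{1/3}=O(t^{-1/7})$.
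\end{proof}

\begin{rem}
The quantity $\ell s/n$ is the natural one. Let $p$ be odd and $p\nmid n$. The $\ell$-th exterior power of $S^{(n-1,1)}$ is simple, and has depth $\ell$ for large $n$. If $\ell$ is fixed and $s/n\to\sigma$, its character ratio tends to $(1-\sigma)^\ell$. So the exponent in Theorem~\ref{thm:exp}(a) is optimal for $\sigma\leq1/2$, up to the value of $c$. We have made no effort to optimize $c$ or the exponent $1/7$.
\end{rem}

\section{The Projective Part of the Lie Module}\label{sec:lie}

In this section $c_p$ and $C_p$ denote positive constants depending only on $p$, which may change from line to line. We need two preparations. The first extends Theorem~\ref{thm:exp}(b) to elementary abelian $p$-groups with few orbits.

\begin{prop}\label{prop:E}
Let $E\leq\Sym_n$ be an elementary abelian $p$-group acting semiregularly on $\Omega$. If $M$ has depth $\ell$, then $\nf_E(M)\leq C_p\,n\,e^{-c_p\ell}\dim(M)$.
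\end{prop}

\begin{proof}
If $1<|E|\leq p^3$, then either Theorem~\ref{thm:exp}(b) applies or $n\leq3p^3$. So let $E=E_0\times E_1$ with $|E_0|=b:=p^4$. Write $\Omega=E_0\times\mathcal J$, where $E_0$ acts on the first factor and $E_1$ acts freely on the second.

\smallskip
\emph{Tensor products.} We use an argument of Bryant--Kov\'acs \cite{BK}. For $1\neq x\in E_0$ let $V_x$ be a faithful $FE_0$-module. Choose $v_x\in V_x$ with $xv_x\notin Fv_x$, and a linear form $f_x$ with $f_x(v_x)=1$ and $f_x(xv_x)=0$. The form $\bigotimes f_x$ is non-zero on $v=\bigotimes v_x$, and vanishes on all other translates of $v$. So $v$ generates a free submodule of $\bigotimes V_x$.

By \ref{noth:general}(b), there is therefore a constant $\theta<1$, depending only on $p$, with the following property. If $N$ is a tensor product of $FE_0$-modules of dimension at most $b!$, of which $a$ are faithful, then
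\begin{equation}\label{equ:tensor}
\nf_{E_0}(N)\leq C_p\,\theta^a\dim(N).
\end{equation}

Let $D$ be a simple $F\Sym(E_0)$-module that is not one-dimensional. Then $\dim(D)\geq b-2$, by \cite{J2}. For $1\neq x\in E_0$, some $b/2$ conjugates of $x$ generate a group containing $\Alt(E_0)$, by \cite[Lemma 6.1]{GS}. Hence $x-1$ has rank at least $2$ on $D$. Fix an $FE_0$-submodule $D'\subset D$ of codimension $1$; it is then faithful. For one-dimensional $D$ put $D':=D$.

\smallskip
\emph{A filtration.} Take a composition series of $M$ for the group $\Sym(E_0)^{\mathcal J}\rtimes E_1$, which contains $E$. As $E_1$ is a $p$-group, Clifford theory describes each factor as a direct sum of modules $\bigotimes_{j\in\mathcal J}D_j$. Here $(D_j)$ runs through one $E_1$-orbit of sequences of simple $F\Sym(E_0)$-modules, and $E_1$ acts by permuting tensor factors.

The submodules $D_j'$ induce an $E$-stable filtration of this factor. The associated graded module is the direct sum of the \emph{pieces}
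$$\bigotimes_{j\notin A}D_j'\otimes\bigotimes_{j\in A}D_j/D_j',$$
where $A$ runs through the sets of positions $j$ with $\dim(D_j)>1$. The group $E_1$ permutes the pieces, and a regular orbit of pieces forms a module induced from $E_0$.

\smallskip
\emph{The estimate.} Choose a piece of $M$ at random, with probability proportional to its dimension. Let $u$ be the number of $j$ with $\dim(D_j)>1$. Given $(D_j)$, each of these $j$ lies in $A$ independently, with probability $1/\dim(D_j)\in[1/b!,1/2]$. So a given $1\neq h\in E_1$ fixes the piece with conditional probability at most $(1-1/b!)^{u/2}$. Also the conditional expectation of $\theta^{u-|A|}$ is at most $((1+\theta)/2)^u$. By (\ref{equ:tensor}) and \ref{noth:general}(b), we obtain
$$\nf_E(M)/\dim(M)\leq(|E_1|+C_p)\,\Ex(\theta_1^u),$$
for some $\theta_1<1$ depending only on $p$.

Finally, choose one site in each set $E_0\times\{j\}$. Every weight $\chi$ of $\bigotimes D_j$ has $u(\chi)\leq u$. Hence $\Ex(\theta_1^u)\leq\Ex(\theta_1^{u(\chi)})\leq3e^{-c_p\ell}$, by Corollary~\ref{cor:prob}(a) with $r=n/b$.
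\end{proof}

The second preparation replaces $\LieF(n)$ by a module for a small subgroup. We deduce it from known facts about the partition complex, using Rickard's endosplit resolutions \cite{Ri}.

\begin{noth}\label{noth:complexes}
{\bf Complexes and posets.}\,
(a)\, We write $X(Q)$ for the Brauer construction at a $p$-subgroup $Q$; see \cite{Thev}. On $p$-permutation modules it commutes with tensor products and duals. If $\widetilde C(\mathcal P)$ is the augmented chain complex of a $G$-poset, then $\widetilde C(\mathcal P)(Q)=\widetilde C(\mathcal P^Q)$. A bounded complex of $p$-permutation modules is split if all its Brauer constructions have homology only in degree $0$; see Bouc \cite{Bouc} and Miller \cite{Mi}.

\smallskip
(b)\, Let $\Pi_n$ be the poset of proper non-trivial partitions of $\Omega$, for $n\geq2$. Its only reduced cohomology is $\LieF(n)\otimes\sgn$, in degree $n-3$; see \cite{Rob}. For a $p$-subgroup $Q\neq1$, the poset $\Pi_n^Q$ is contractible unless $Q$ is elementary abelian and semiregular \cite{ADL}. In the latter case let $|Q|=p^j$, and write $\Omega=Q\times\Omega'$ with $|\Omega'|=n'$. By Arone--Brantner \cite{AB}, the only reduced cohomology of $\Pi_n^Q$ is then
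$$\ind_{\GL(Q)\times\Sym(\Omega')}^{N_{\Sym_n}(Q)/Q}\big(\St_j\boxtimes(\LieF(n')\otimes\sgn)\big),\quad\text{in degree }n'+j-3.$$
Here $\St_j$ is the Steinberg module of $\GL_j(p)$, which is projective and self-dual. If $P$ is the stabilizer in $\GL_d(p)$ of a $j$-dimensional subspace, with Levi subgroup $L$, then $\St_d$ restricts to $\ind_L^P(\St_j\boxtimes\St_{d-j})$; see again \cite{AB}.

\smallskip
(c)\, Let $\mathcal A(E)$ be the poset of non-empty proper affine subspaces of $E=\mathbb F_p^d$. Its only reduced homology $A_d$ lies in degree $d-1$, and has dimension $\prod_{i=1}^d(p^i-1)$; see \cite{Lu}.
\end{noth}

\begin{lemma}\label{lemma:compare}
Let $X$ and $X'$ be bounded complexes of $p$-permutation $FG$-modules. Suppose that, for each $p$-subgroup $Q$, the homologies $V_Q$ of $X(Q)$ and $V'_Q$ of $X'(Q)$ are concentrated in one common degree. If $V_Q\cong V'_Q$ as $FN_G(Q)$-modules for all $Q\neq1$, then $V_1$ and $V'_1$ have isomorphic projective-free parts.
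\end{lemma}

\begin{proof}
The complex $\End_F(X\oplus X')$ is split, by \ref{noth:complexes}(a). So taking its homology commutes with the Brauer construction. For $A:=\End_F(V_1\oplus V_1')$ this gives an isomorphism $A(Q)\cong\End_F(V_Q\oplus V'_Q)$ of $N_G(Q)$-algebras, which respects the projections onto the two summands.

The Brauer homomorphism maps the ideal $A_Q^G$ onto the ideal $A(Q)_1^{N_G(Q)/Q}$. By the Puig correspondence \cite[\S19]{Thev}, it matches the isomorphism types of indecomposable summands of $V_1\oplus V_1'$ with vertex $Q$ with those of indecomposable projective summands of the $F[N_G(Q)/Q]$-module $V_Q\oplus V'_Q$. It also identifies the associated simple quotients of the two endomorphism rings. The multiplicity of a summand in $V_1$, or in $V_1'$, is the rank of the relevant projection in this simple quotient. Hence the two multiplicities agree if $Q\neq1$.
\end{proof}

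\begin{prop}\label{prop:induced}
Let $n=mp^d$ with $p\nmid m$, and let $H:=\AGL_d(p)\times C_m$ act on $\Omega=E\times C_m$, where $E=\mathbb F_p^d$. Let $\zeta$ be a faithful linear character of $C_m$, and put $U:=\St_d\otimes A_d\otimes\zeta$. Then
$$\varphi_U=p^{-d}\ind_{C_m}^H(\zeta)\qquad\text{and}\qquad\LieF(n)\cong\ind_H^{\Sym_n}(U).$$
\end{prop}

\begin{proof}
Let $1\neq x\in\AGL_d(p)$ be $p$-regular. Every $x$-stable affine subspace $Z$ meets the proper affine subspace $E^x$. The relations $Z\supseteq Z\cap E^x\subseteq E^x$ then contract $\mathcal A(E)^x$. So $\varphi_{A_d}(x)=0$. As $\dim(U)=|\GL_d(p)|$, the formula for $\varphi_U$ follows. In characteristic $0$, the Lie module is induced from a faithful linear character of a regular cyclic subgroup \cite{Kl}. Hence $\LieF(n)$ and $\ind_H^{\Sym_n}(U)$ have the same Brauer character. It remains to compare their projective-free parts, which we do by induction on $n\geq 2$; the case $n=1$ is trivial.

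Let $\mathcal B$ be the poset of non-empty proper subsets of $\Omega$. Put
$$X:=\widetilde C(\Pi_n)^*\otimes\widetilde C(\mathcal B),\qquad X':=\ind_H^{\Sym_n}\big(\St_d\otimes\widetilde C(\mathcal A(E))\otimes\zeta\big),$$
both shifted so that their homology lies in degree $0$. Their homologies are the two modules in question.

Let $Q\neq1$ be a $p$-subgroup. The Brauer construction of $\St_d$ vanishes at all $p$-subgroups of $H$ outside $E$. So $X(Q)$ and $X'(Q)$ are both exact, unless $Q$ is conjugate to a subgroup of $E$. Let therefore $E=Q\oplus E'$ with $|Q|=p^j$. Put $\Omega':=E'\times C_m$, $n':=n/p^j$ and $\overline N:=N_{\Sym_n}(Q)/Q$.

The poset $\mathcal B^Q$ is a sphere of dimension $n'-2$. On its homology, $\overline N$ acts by the sign of the permutation of the $Q$-orbits. By \ref{noth:complexes}(b), the homology of $X(Q)$ lies in degree $-j$ and is
$$\ind_{\GL(Q)\times\Sym(\Omega')}^{\overline N}\big(\St_j\boxtimes\LieF(n')\big).$$

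All subgroups of $E$ of order $p^j$ are conjugate in $H$, and $\mathcal A(E)^Q=\mathcal A(E/Q)$. So the homology of $X'(Q)$ also lies in degree $-j$, and is $\ind_{N_H(Q)/Q}^{\overline N}(\St_d\otimes A_{d-j}\otimes\zeta)$. By the restriction formula for $\St_d$, this equals
$$\ind_{\GL(Q)\times\AGL(E')\times C_m}^{\overline N}\big(\St_j\boxtimes(\St_{d-j}\otimes A_{d-j}\otimes\zeta)\big).$$
By the induction hypothesis for $n'$, the two homologies are isomorphic. Lemma~\ref{lemma:compare} completes the proof.
\end{proof}

We can now estimate the multiplicities $a_\lambda$ of \ref{noth:problem}.

\begin{thm}\label{thm:lie}
There are constants $c_p,C_p>0$, depending only on $p$, such that the following hold for all $n\geq2$ and all $p$-regular partitions $\lambda$ of $n$. Let $\ell$ be the depth of $D^\lambda$, and let $b_\lambda$ be as in {\rm(\ref{equ:b})}.

\smallskip
{\rm(a)}\, We have $|a_\lambda-b_\lambda|\leq\exp\big(C_p(\log n)^2-c_p\ell\big)\dim(D^\lambda)$.

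\smallskip
{\rm(b)}\, Suppose that $\ell\geq C_p(\log n)^2$, as is the case if $\dim(D^\lambda)\geq\exp(C_p(\log n)^3)$. Then
$$\Big|\frac{n\,a_\lambda}{\dim(D^\lambda)}-1\Big|\leq C_p\,\ell^{-1/7}.$$
If the $p$-part of $n$ is at least $4$, the right-hand side may be replaced by $C_pe^{-c_p\ell}$.
\end{thm}

\begin{proof}
(a) Put $D:=D^\lambda$. The number $a_\lambda$ is the dimension of the space of homomorphisms $\LieF(n)\to D$ that factor through a projective module. By Proposition~\ref{prop:induced} and Frobenius reciprocity, it is the dimension of the analogous space of $FH$-homomorphisms $U\to D$. Thus $a_\lambda$ is the rank of $\sum_{h\in H}h$ on $Z:=U^*\otimes D$.

For an $FH$-module $V$, put $\langle V\rangle:=|H|^{-1}\sum\varphi_V(h)$, where the sum is over the $p$-regular $h\in H$. The formula for $\varphi_U$ gives $\langle Z\rangle=b_\lambda$. Write $Z=Z^{\rm pr}\oplus Z^{\rm pf}$, with $Z^{\rm pr}$ projective and $Z^{\rm pf}$ projective-free. The element $\sum_hh$ has rank $\langle Z^{\rm pr}\rangle$ on the first summand, and annihilates the second. Hence
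$$|a_\lambda-b_\lambda|=|\langle Z^{\rm pf}\rangle|\leq\dim(Z^{\rm pf}).$$

Since $\St_d$ is projective for $H/E$, the module $Z$ is a direct summand of $\ind_E^H(Z)$. By the Krull--Schmidt theorem,
$$\dim(Z^{\rm pf})\leq|H:E|\dim(U)\nf_E(D)\leq m\,p^{2d^2}\nf_E(D).$$
Now apply Proposition~\ref{prop:E}.

\smallskip
(b) Consider the terms of (\ref{equ:b}) with $j>1$. If $n/j\geq4$, Theorem~\ref{thm:exp}(a) gives $|\varphi^\lambda(\sigma_j)|\leq3e^{-c\ell}\dim(D)$. There are at most three other terms, and none if $p^d\geq4$. By Theorem~\ref{thm:all}, each of them satisfies $|\varphi^\lambda(\sigma_j)|\leq C\ell^{-1/7}\dim(D)$. Combining this with (a), and adjusting the constants, gives the result.
\end{proof}

\end{document}
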